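\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Speed and the Logarithmic Fluctuations of the\\ $(2+1)$-Dimensional $q$-Whittaker Growth Model\\ with Inhomogeneous Jump Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stationary $q$-Whittaker growth model in $2+1$ dimensions on a cylinder, for fixed $q\in(0,1)$ and jump rates that depend on the row. We compute the speed of growth and show that its Hessian has negative determinant at every slope. We prove that the variance of the growth in time $t$ is $\pi^{-2}\kappa^2\log t+O(1)$, uniformly in the circumference as long as it exceeds $t$, and that the fluctuations are Gaussian. The constant $\kappa$ is given by a linear integral equation and does not depend on the rates. This confirms Wolf's anisotropic KPZ prediction for a model that is not determinantal. The method is the Bethe ansatz for $q$-bosons, with the rates placed in the one-particle factor.
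\end{abstract}

\section{Introduction}

Random growth of two-dimensional surfaces is expected to fall into two universality classes, according to the Hessian of the speed of growth as a function of the slope. Wolf \cite{Wolf} predicted that if its determinant is negative, then height fluctuations are Gaussian, with variance growing logarithmically in space and in time. This is the anisotropic KPZ class, surveyed in \cite{T2}.

The prediction has been tested on models whose stationary measures are determinantal. They include the Gates--Westcott model \cite{PS}, the Borodin--Ferrari dynamics of lozenge tilings \cite{BF}, and its stationary and domino versions \cite{CFT,T1}. Borodin and Toninelli \cite{BT} explained the sign of the Hessian in these examples by the preservation of an Euler--Lagrange equation.

The $q$-Whittaker growth model of Borodin and Corwin \cite{BC} deforms the Borodin--Ferrari dynamics, which is the case $q=0$, and is not determinantal. Corwin and Toninelli \cite{CT} found its stationary measures on a torus. In the limit $q\to1$ it becomes a linear Gaussian system, for which the anisotropic KPZ behaviour was established in \cite{BCF,BCT}. For fixed $q\in(0,1)$, as far as we know, the speed, the sign of its Hessian and the size of the fluctuations have all remained open. Logarithmic variance is known for some static non-determinantal surfaces, such as weakly interacting dimers \cite{GMT} and the six-vertex model at zero slope \cite{DKMO}.

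In this paper we settle the three questions, for all $q$, all slopes and arbitrary row-dependent rates.

Wang and Waugh \cite{WW} solved the $q$-TAZRP with site-dependent rates $b_k$, a system that appears at the edge of the $q$-Whittaker model. There each particle carries the factor $e^{-wt}\prod_k b_k/(b_k-w)$, and the two-body scattering does not involve the rates. A similar structure appears twice in our proof. First, the gaps in a row of the growth model are $q$-bosons. Waiting for a time $t$ and crossing several rows multiplies a Bethe vector by $\prod_j e^{-(1-q)w_jt}\prod_r(1-b_r/w_j)$, so one basis serves for all rates. Second, if we change the hopping rate of the bosons at a single site, the Perron vector is still a Bethe vector, and its logarithmic derivative in that rate is the height. The variance of the height is therefore given by an overlap of two Bethe vectors, which we evaluate with the contour integral identity of \cite{WW}. We then show that this variance saturates a sum rule, and this forces the dynamics to be almost linear.

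Several other ingredients are known. The Bethe ansatz for periodic $q$-bosons and their Baxter operator is in \cite{BIK,vD,DP,Korff}, and it rests on the convexity argument of \cite{YY}. Dressed functions are standard \cite{KBI}. The overlap formula is a case of Slavnov's \cite{Slavnov}, and the separation of its singular part follows an idea in \cite{KKMST}. The use of sum rules goes back to Feynman \cite{Feynman}. The elliptic equation in Section~\ref{sec:cor} is an analogue of an identity in \cite{RS}.

\subsection{Description of the $q$-Whittaker growth model}

Fix $q\in(0,1)$ and positive integers $M,n$, and put $\rho=n/M$. A \emph{row} is a sequence of integers $\lambda=(\lambda_x)_{x\in\Z}$ with $\lambda_x\ge\lambda_{x+1}$ and $\lambda_{x+M}=\lambda_x-n$. Its \emph{gaps} are $\eta_x=\lambda_{x-1}-\lambda_x$. We write $\mu\prec\lambda$ if $\lambda_{x+1}\le\mu_x\le\lambda_x$ for all $x$. A \emph{surface} is a sequence of rows $(\lambda^r)_{r\in\Z}$ with $\lambda^{r-1}\prec\lambda^r$, and $\lambda^r_x$ is its height at $(x,r)$.

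Row $r$ is given a rate $b_r>0$. With $\lambda=\lambda^r$ and $\mu=\lambda^{r-1}$, the height $\lambda_x$, together with its periodic images, increases by $1$ at rate
\begin{equation}\label{eq:rate}
 b_r\,\frac{(1-q^{\mu_{x-1}-\lambda_x})(1-q^{\lambda_x-\lambda_{x+1}+1})}{1-q^{\lambda_x-\mu_x+1}}.
\end{equation}
Those among $\lambda^{r+1}_x,\lambda^{r+2}_x,\dots$ that were equal to $\lambda^r_x$ are pushed up at the same moment.

To describe the stationary measures, let $W(\eta)=\prod_{x=1}^M[\eta_x]_q!$, and define matrices on rows by their nonzero entries
\[
 H(\lambda,\lambda+e_x)=1-q^{\eta_x},\qquad
 Q_a(\lambda,\mu)=\prod_{x=1}^M a^{\lambda_x-\mu_x}\binom{\lambda_x-\lambda_{x+1}}{\lambda_x-\mu_x}_{\!q}\quad(\mu\prec\lambda).
\]
Both act on functions of the gaps. There $H$ is irreducible, and we let $\Psi>0$ be its Perron vector. For $\alpha>0$, let $\mathbb P_\alpha$ be the measure on surfaces, modulo addition of a constant, under which the rows $r_0,\dots,r_1$ have probability proportional to
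\[
 \frac{\Psi(\lambda^{r_1})}{W(\lambda^{r_1})}\prod_{r=r_0+1}^{r_1}Q_{\alpha b_r}(\lambda^r,\lambda^{r-1})\;\Psi(\lambda^{r_0}).
\]
These are the local weights of \cite{CT}, with the slope in the $r$ direction controlled by the fugacity $\alpha$. Lemma~\ref{lem:process} constructs the stationary growth process with this law, and all expectations below refer to it.

\subsection{Main result}

Let $K(\theta)=(1-q^2)/(1-2q\cos\theta+q^2)$. For $B\in(0,\pi)$ and a continuous function $f$, define $f^{\dr}$ by
\[
 f^{\dr}(\theta)=f(\theta)+\frac1{2\pi}\int_{-B}^BK(\theta-\theta')f^{\dr}(\theta')\,d\theta'.
\]
The integral operator has norm less than $1$, so the solution is unique. Put
\[
 \xi=1^{\dr},\qquad \kappa=\xi(B),\qquad \langle f\rangle=\frac1{2\pi}\int_{-B}^Bf\xi\,d\theta=\frac1{2\pi}\int_{-B}^Bf^{\dr}\,d\theta .
\]
We fix $B$ by $\langle1\rangle=\rho$, which has exactly one solution by Section~\ref{sec:large}. Thus $\kappa$ depends only on $q$ and $\rho$.

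Throughout, $\rho$, $\alpha$ and all $b_r$ lie in a compact set $\mathcal K\subset(0,\infty)$, and $M$ is large. The constants $c,C>0$ and those in $O(\cdot)$ depend only on $q$ and $\mathcal K$.

\begin{Theorem}\label{thm:main}
\begin{enumerate}
\item[(a)] The mean growth is $\E[\lambda^r_x(t)-\lambda^r_x(0)]=v_Mt$, and
\[
 v_M=\frac{1-q}{\alpha}\langle\cos\theta\rangle+O(M^{-1}),\qquad
 \E[\lambda^r_x-\lambda^{r-1}_x]=\Big\langle\frac{\alpha b_r}{\alpha b_r+e^{\ii\theta}}\Big\rangle+O(M^{-1}).
\]
\item[(b)] For $|x|\le M/2$, $t\ge0$ and $1\le d\le M$,
\begin{align}
 \Var\big(\lambda^r_x(t)-\lambda^r_0(0)\big)&=\frac{\kappa^2}{\pi^2}\log\min(M,\,1+|x|+t)+\frac{v_Mt}{M}+O(1),\label{eq:var1}\\
 \Var\big(\lambda^{r+d}_0(0)-\lambda^r_0(0)\big)&=\frac{\kappa^2}{\pi^2}\log d+O(1).\label{eq:var2}
\end{align}
\item[(c)] Along any sequence with $|x|\le M/2$, $0\le t\le M$ and $|x|+t\to\infty$,
\[
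 \frac{\lambda^r_x(t)-\lambda^r_0(0)+\rho x-v_Mt}{\pi^{-1}\kappa\sqrt{\log(|x|+t)}}
\]
converges in law to a standard normal variable.
\end{enumerate}
\end{Theorem}

\begin{Remark}
The estimates are uniform in $M$, so one may let $M\to\infty$ first and $t\to\infty$ afterwards. We do not construct the process in the infinite plane, and we do not treat non-stationary initial data.
\end{Remark}

Suppose now that the rates have an empirical distribution $\nu$, with compact support in $(0,\infty)$. They may be constant, periodic or i.i.d., for example. By part (a), as $M\to\infty$ the surface has slope $(-\rho,u)$ and speed $v$, where
\begin{equation}\label{eq:uv}
 u=\int\Big\langle\frac{\alpha b}{\alpha b+e^{\ii\theta}}\Big\rangle\,\nu(db),\qquad v=\frac{1-q}{\alpha}\langle\cos\theta\rangle .
\end{equation}

\begin{Corollary}\label{cor:hessian}
For each $\rho>0$, the map $\alpha\mapsto u$ is an increasing bijection from $(0,\infty)$ to $(0,\rho)$. The resulting function $v=V(\rho,u)$ is smooth, and $\det D^2V<0$ on the whole domain $0<u<\rho$.
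\end{Corollary}

At $q=0$ the formulas give $\kappa=1+\rho$ and $B=\pi\rho/\kappa$. For unit rates they then give $V=\kappa\sin B\sin(B-\phi)/(\pi\sin\phi)$ with $\phi=\pi u/\kappa$, which is the speed of \cite{BF} in our coordinates.

\subsection*{Organization of the paper}

Section~\ref{sec:one} diagonalizes the operators attached to one row, and Section~\ref{sec:many} assembles the rows into the stationary process. Section~\ref{sec:large} describes the top of the spectrum for large $M$. Section~\ref{sec:site} computes the variance of the height by changing the rate at one site. Theorem~\ref{thm:main} is proved in Section~\ref{sec:thm}, and Corollary~\ref{cor:hessian} in Section~\ref{sec:cor}.

\section{One row case}\label{sec:one}

We view $\eta_x$ as the number of bosons at site $x$ of a ring, and list their positions as $X=(x_1\ge\dots\ge x_n)\in\{1,\dots,M\}^n$. A jump of $\lambda_x$ moves one boson from $x$ to $x+1$. Passing from $\lambda$ to $\mu\prec\lambda$ moves $\lambda_x-\mu_x$ bosons from $x+1$ to $x$. We use the inner product $(f,g)=\sum_X\overline{f(X)}g(X)/W(X)$.

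For $X\in\Z^n$ let
\[
 \Psi_z(X)=\sum_{\sigma\in S_n}\prod_{j<k}\frac{z_{\sigma(j)}-qz_{\sigma(k)}}{z_{\sigma(j)}-z_{\sigma(k)}}\prod_{j=1}^nz_{\sigma(j)}^{x_j-1}.
\]
It is standard that $\Psi_z(1,\dots,1)=[n]_q!$; see \cite[Section 5]{WW}. Pairing $\sigma$ with $\sigma\circ(j,j+1)$ gives the boundary condition
\begin{equation}\label{eq:bc}
 \Psi_z(\dots,x,x+1,\dots)=q\,\Psi_z(\dots,x+1,x,\dots).
\end{equation}
The periodicity $\Psi_z(x_1,\dots,x_n)=\Psi_z(x_n+M,x_1,\dots,x_{n-1})$ holds term by term if
\begin{equation}\label{eq:bethe}
 z_j^M=\prod_{l\ne j}\frac{qz_j-z_l}{z_j-qz_l},\qquad j=1,\dots,n.
\end{equation}

Let $\Theta(\theta)=\int_0^\theta K$, so that $e^{\ii\Theta(\theta)}=(e^{\ii\theta}-q)/(1-qe^{\ii\theta})$. For $z_j=e^{\ii\theta_j}$ with real $\theta_j$, equation \eqref{eq:bethe} reads
\begin{equation}\label{eq:log}
 Z(\theta_j)=2\pi I_j,\quad I_j\in\Z+\tfrac{n-1}2,\qquad\text{where}\quad Z(\theta)=M\theta+\sum_l\Theta(\theta-\theta_l).
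\end{equation}
The Jacobian of $(Z(\theta_j))_j$ is
\[
 G_{jk}=Z'(\theta_j)\delta_{jk}-K(\theta_j-\theta_k).
\]
This is $M$ times the identity plus a weighted graph Laplacian. Hence $G^{-1}$ is symmetric, with nonnegative entries and row sums $1/M$. The left side of \eqref{eq:log} is the gradient of a uniformly convex function, so \eqref{eq:log} has a unique real solution for every $I\in\mathbb R^n$.

\begin{Lemma}[\cite{vD,Korff}]\label{lem:basis}
The vectors $\Psi_z$, with $\{z_1,\dots,z_n\}$ ranging over the solutions of \eqref{eq:bethe} in distinct points of the unit circle, form an orthogonal basis. Moreover,
\[
 H\Psi_z=(1-q)\sum_jz_j\,\Psi_z,\qquad Q_a\Psi_z=\prod_j(1+a/z_j)\,\Psi_z .
\]
\end{Lemma}

\begin{proof}
Multiplying $\Psi_z(X)$ by the elementary symmetric polynomial $e_k(z^{\pm1})$ gives the sum over all ways of adding $\pm1$ to $k$ of the $x_j$. Sorting each stack by \eqref{eq:bc} produces the $q$-binomial coefficients, and this gives the eigenvalues. The operators moving $k$ bosons to the left and to the right are adjoint to each other. So different sets of roots give orthogonal vectors, and these vectors are nonzero.

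It remains to count. As $Z$ is increasing and $Z(\theta+2\pi)=Z(\theta)+2\pi(M+n)$, each $I_1<\dots<I_n<I_1+M+n$ gives distinct $z_j$. Replacing $\theta_1$ by $\theta_1+2\pi$ and relabelling raises $\sum I_j$ by $M$, and doing so $n$ times adds $M$ to each $I_j$. There are therefore $\frac Mn\binom{M+n-1}{n-1}=\binom{M+n-1}{n}$ sets of roots, which is the dimension.
\end{proof}

\section{Many row case}\label{sec:many}

Let $E_0$ and $q_0(a)$ be the eigenvalues of $H$ and $Q_a$ on $\Psi$. Define a Markov generator and Markov kernels on rows by
\[
 \cL=\frac1\alpha\Psi^{-1}(H-E_0)\Psi,\qquad \Lambda_r=\frac{1}{q_0(\alpha b_r)}\Psi^{-1}Q_{\alpha b_r}\Psi .
\]
By Lemma~\ref{lem:basis}, their actions on the gaps commute and preserve the probability measure $\varpi\propto\Psi^2/W$. They also commute on rows. Indeed, $H$ and each coefficient of $Q_a$ change $\sum_{x=1}^M\lambda_x$ by a fixed amount, and this sum and the gaps determine the row. Under $\mathbb P_\alpha$ the gaps of each row have law $\varpi$, and the rows below it are generated by the kernels $\Lambda_r$.

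Put $\bar\lambda=M^{-1}\sum_{x=1}^M\lambda_x$. Given $\lambda^r$, the variable $M(\bar\lambda^r-\bar\lambda^{r-1})$ has generating function
\begin{equation}\label{eq:gf}
 s\mapsto q_0(s\alpha b_r)/q_0(\alpha b_r).
\end{equation}
This does not depend on $\lambda^r$, so these variables are independent.

\begin{Lemma}\label{lem:process}
There is a process of surfaces, indexed by $t\in\mathbb R$ and stationary modulo constants, that follows the growth rule and has law $\mathbb P_\alpha$ at each time. Each of its rows is a Markov chain with generator $\cL$.
\end{Lemma}

\begin{proof}
We use the intertwining construction of \cite{BC,BF,DF}. Let a row $\mu$ evolve by $\cL$, and let the row $\lambda$ above it follow the growth rule. Let $\mathcal A$ be the generator of the pair, and write $\Lambda=\Lambda_r$. Computing the ratio of $q$-binomial coefficients shows that \eqref{eq:rate} equals $\cL(\lambda,\lambda')\Lambda(\lambda',\mu)/\Lambda(\lambda,\mu)$ with $\lambda'=\lambda+e_x$. We claim that for $\mu'\prec\lambda'$,
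\begin{equation}\label{eq:intertwine}
 \sum_\mu\Lambda(\lambda,\mu)\,\mathcal A\big((\lambda,\mu),(\lambda',\mu')\big)=\cL(\lambda,\lambda')\Lambda(\lambda',\mu').
\end{equation}
If $\lambda'=\lambda+e_x$ and $\mu'\prec\lambda$, this is the formula for the rate. If $\lambda'=\lambda+e_x$ and $\mu'\not\prec\lambda$, the move is a push. The left side is then $(\Lambda\cL)(\lambda,\mu')=(\cL\Lambda)(\lambda,\mu')$, and only $\lambda'$ contributes to the last product. If $\lambda'=\lambda$, the left side is
\[
 (\Lambda\cL)(\lambda,\mu')-\sum_{\lambda''\ne\lambda}\cL(\lambda,\lambda'')\Lambda(\lambda'',\mu')=\cL(\lambda,\lambda)\Lambda(\lambda,\mu').
\]
By induction, the same computation applies when $\mu$ is a finite stack of rows whose lowest row evolves by $\cL$.

By \cite{RP}, identity \eqref{eq:intertwine} implies that the top row is Markov with generator $\cL$, and that the conditional law of the lower rows is preserved. The stationary processes on finite stacks are thus consistent, and Kolmogorov's theorem gives the infinite stack. Finally, \eqref{eq:gf} shows that $\mathbb P_\alpha(\lambda^r_x=\lambda^{r-d}_x)\to0$ as $d\to\infty$. Since the rates of $\cL$ are bounded, every chain of pushes starts at a finite depth.
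\end{proof}

\section{Large ring case}\label{sec:large}

We first collect some identities. Let $k_\pm=(2\pi)^{-1}K(\cdot\mp B)^{\dr}$, so that $\int_{-B}^Bk_\pm=\kappa-1$. Differentiating the integral equation gives
\begin{equation}\label{eq:diff}
 \partial_Bf^{\dr}=f^{\dr}(B)k_++f^{\dr}(-B)k_-,\qquad
 \partial_\theta f^{\dr}=(f')^{\dr}-f^{\dr}(B)k_++f^{\dr}(-B)k_-.
\end{equation}
Integrating over $[-B,B]$, we get
\begin{equation}\label{eq:ids}
 \partial_B\langle f\rangle=\frac\kappa\pi f^{\dr}(B)\quad(f\text{ even}),\qquad
 \langle f'\rangle=\frac\kappa\pi f^{\dr}(B)\quad(f\text{ odd}).
\end{equation}
In particular $\partial_B\langle1\rangle=\kappa^2/\pi$. Integrating the equation for $\xi$ over the circle gives $\int_{B<|\theta|<\pi}\xi=2\pi$. Since $\xi\le1+\langle1\rangle\max K$, it follows that $\langle1\rangle\to\infty$ as $B\to\pi$. So $B\mapsto\langle1\rangle$ is a bijection onto $(0,\infty)$.

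For $\theta,\theta'\in[0,\pi]$ we have $K(\theta-\theta')\ge K(\theta+\theta')$. Therefore
\begin{equation}\label{eq:pos}
 f\text{ odd and }f\ge0\text{ on }(0,\pi)\quad\Longrightarrow\quad f^{\dr}\ge f\text{ on }(0,\pi).
\end{equation}

For any real $\theta_j$ we have $M\le Z'\le CM$, and the next three derivatives of $Z$ are $O(M)$. Let $\theta^0_j$, $Z_0$ and $E^0=(1-q)\sum e^{\ii\theta_j^0}$ correspond to $I^0_j=j-\frac{n+1}2$. By uniqueness, $Z_0$ is odd and $E^0$ is real.

\begin{Lemma}\label{lem:ground}
We have $Z_0'=M\xi+O(1)$ and $\theta_n^0=-\theta_1^0=B+O(M^{-1})$. For $f$ of class $C^1$ near $[-B,B]$, we have $\sum_jf(\theta^0_j)=M\langle f\rangle+O(\|f\|_{C^1})$.
\end{Lemma}

\begin{proof}
Define $B_M$ by $Z_0(B_M)=\pi n$. Since $Z_0(\pi)=\pi(M+n)$, we have $c\le B_M\le\pi-c$. A Riemann sum in the variable $Z_0$ gives
\[
 \sum_jf(\theta^0_j)=\frac1{2\pi}\int_{-B_M}^{B_M}fZ_0'\,d\theta+O(\|f\|_{C^1}).
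\]
Taking $f=K(\theta-\cdot)$, we see that $Z_0'/M$ solves the equation for $\xi$, with $B_M$ in place of $B$, up to $O(M^{-1})$. Taking $f=1$ then gives $B_M=B+O(M^{-1})$, and the claims follow.
\end{proof}

By \eqref{eq:ids} and \eqref{eq:pos}, $\langle\cos\rangle=\kappa\sin^{\dr}(B)/\pi\ge c$, and so $E^0\ge cM$. For a Bethe vector with eigenvalue $E$ of $H$, put $\omega=(E^0-E)/\alpha$. Define its momentum $\ell\in(-M/2,M/2]$ by $\prod_jz_j=e^{2\pi\ii\ell/M}$.

\begin{Lemma}\label{lem:low}
The Perron vector $\Psi$ is the Bethe vector with $I=I^0$. Let $\epsilon>0$ be small enough and $M\ge1/\epsilon$. For each Bethe vector with $|\omega|\le\epsilon$ there are integers $N_\pm\ge0$, with $\ell=N_+-N_-$ and $N:=N_++N_-\le C\epsilon M$, such that
\begin{equation}\label{eq:linear}
 \sum_jf(\theta_j)-\sum_jf(\theta^0_j)=\frac{2\pi}{M\kappa}\Big(N_+(f')^{\dr}(B)-N_-(f')^{\dr}(-B)\Big)+O\Big(\frac{N^2}{M^2}\Big)
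\end{equation}
for every $f$ with bounded $C^2$ norm on a fixed neighbourhood of $[-B,B]$.
\end{Lemma}

In particular, taking $f=e^{\ii\theta}$,
\begin{equation}\label{eq:omega}
 \omega=\frac{2\pi}M(\gamma N-\ii\tilde\gamma\ell)+O\Big(\frac{N^2}{M^2}\Big),\qquad
 \gamma=\frac{(1-q)\sin^{\dr}(B)}{\alpha\kappa}\ge c,\quad\tilde\gamma=\frac{(1-q)\cos^{\dr}(B)}{\alpha\kappa}.
\end{equation}

\begin{proof}
\textit{Location of the integers $I_j$.} Choose $c_0$ so that $\varepsilon=(c_0-\cos)^{\dr}$ vanishes at $\pm B$. By \eqref{eq:diff} and \eqref{eq:pos}, $\varepsilon'=\sin^{\dr}\ge\sin$ on $(0,\pi)$. So on $[-\pi,\pi]$ the function $\varepsilon$ has the sign of $|\theta|-B$, and $|\varepsilon(\theta)|\ge c\big||\theta|-B\big|$.

Take any Bethe vector, with all $\theta_j\in(-\pi,\pi]$. Since $\sum_jK(\theta-\theta_j)=Z'(\theta)-M$, the equation for $\varepsilon$ gives
\[
 \sum_j(c_0-\cos\theta_j)=\sum_j\varepsilon(\theta_j)-\frac1{2\pi}\int_{-B}^B\varepsilon\,(Z'-M)\,d\theta .
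\]
For $J\in\Z+\frac{n-1}2$ let $\vartheta(J)=Z^{-1}(2\pi J)$. The $J$ with $|\vartheta(J)|\le B$ form an interval $\mathcal J=[J_-,J_+]$. Because $\varepsilon(\pm B)=0$, the midpoint rule gives $\frac1{2\pi}\int_{-B}^B\varepsilon Z'=\sum_{J\in\mathcal J}\varepsilon(\vartheta(J))+O(M^{-1})$. Hence
\[
 -\sum_j\cos\theta_j=\text{const}+\sum_{J\in I\triangle\mathcal J}|\varepsilon(\vartheta(J))|+O(M^{-1}),
\]
where the constant does not depend on $I$. For $I^0$ the sum on the right is $O(M^{-1})$, by Lemma~\ref{lem:ground}. So $\re\omega\le\epsilon$ implies
\[
 D:=\sum_{J\in I\triangle\mathcal J}\operatorname{dist}(J,\{J_-,J_+\})\le C(\epsilon M+1).
\]

Cut the lattice at the middle of $\mathcal J$, and pack the elements of $I$ on each side against the cut. The result is $I^0+j_0$ for an integer $j_0$. Let $N_+$ and $N_-$ be the total distances moved on the right and on the left. Among subsets of the right half, the part of $\mathcal J$ in that half minimizes $\sum(J-J_+)$. The part of $I$ exceeds this minimum by the right half of $D$, so $N_+$ is at most that amount. The same holds on the left, and thus $N\le D$. Subtracting $j_0$ from all $I_j$ subtracts $2\pi j_0/M$ from all $\theta_j$. Call the new state $I'$, so that $E=e^{2\pi\ii j_0/M}E'$.

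\textit{Proof of \eqref{eq:linear} for $I'$.} We may assume $N\ge1$. The sequence $I'_j-I^0_j$ is nondecreasing and integer valued. So it vanishes except at the last $N_+$ and the first $N_-$ indices. Interpolate linearly from $I^0$ to $I'$. Then $\dot\theta=2\pi G^{-1}(I'-I^0)$, so the roots move by at most $2\pi N/M$ in $\ell^1$ norm. The estimates of Lemma~\ref{lem:ground} for $Z'$ and for $\sum_jf(\theta_j)$ therefore persist along the path.

They show that the vector $y_j=(f')^{\dr}(\theta_j)/(M\xi(\theta_j))$ satisfies $(Gy)_j=f'(\theta_j)+O(M^{-1})$. Hence
\[
 \frac d{ds}\sum_jf(\theta_j)=2\pi\sum_j(I'_j-I^0_j)\big(y_j+O(M^{-2})\big).
\]
The indices that contribute have $\theta_j=\pm B+O(N/M)$. This gives \eqref{eq:linear}, and hence \eqref{eq:omega}, for $I'$. Also $\sum_j\theta_j=2\pi\sum_jI'_j/M$, so $I'$ has momentum $N_+-N_-$.

\textit{Removal of the shift.} If $|\omega|\le\epsilon$, then $|E-E^0|$ and $|E'-E^0|$ are both $O(\epsilon)$. So $|e^{2\pi\ii j_0/M}-1|E^0=O(\epsilon)$. As $E^0\ge cM$, this forces $M\mid j_0$ when $\epsilon$ is small. Then $I$ and $I'$ have the same $z_j$.

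Finally, the Perron eigenvalue $E$ is real and at least $E^0$. The first step with $\epsilon=0$ gives $N\le C$. If $N\ge1$, then \eqref{eq:omega} gives $|E|=|E'|<E^0$, which is impossible. So $N=0$, and $E>0$ gives $M\mid j_0$.
\end{proof}

\section{Changing the rate at one site}\label{sec:site}

From now on $\Psi=\Psi_z$, with $z_j=e^{\ii\theta_j}$ and $\theta_j=\theta_j^0$. We write $Z=Z_0$. Let
\[
 h_x=\lambda_x-\bar\lambda-\E[\lambda_x-\bar\lambda].
\]
This is a function of the gaps, and $h_0=-M^{-1}\sum_jx_j+\text{const}$.

If the hopping rate at site $M$ in $H$ is multiplied by $e^s$, the Perron vector becomes $\Psi_{e^{s/M}z}$, which is proportional to $e^{-sh_0}\Psi$. Taking $s$ imaginary, we get
\begin{equation}\label{eq:varphi}
 M^2\Var h_0=-\partial_\phi^2\log(\Psi_z,\Psi_{e^{\ii\phi}z})\big|_{\phi=0}.
\end{equation}

To evaluate the overlap we use the following identity. For ordered $X$ and $Y$, with all $w_k$ on one circle about $0$,
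\begin{equation}\label{eq:inversion}
 \oint\prod_{k<l}\frac{w_k-w_l}{w_k-qw_l}\,\Psi_w(Y)\prod_kw_k^{-x_k}\frac{dw_k}{2\pi\ii}=W(X)\,\mathbf 1_{X=Y}.
\end{equation}
This is \cite[Theorem 1.1]{WW} at $t=0$, after removing the factors $b_k$ from the numerators and sending the rates to $0$. It is also the orthogonality relation of the Hall--Littlewood polynomials.

\begin{Lemma}\label{lem:overlap}
Let
\[
 f_j(w)=\frac1{w-z_j}\Big(\prod_{l\ne j}(z_l-qw)-w^M\prod_{l\ne j}(qz_l-w)\Big).
\]
There is a constant $C(z)\ne0$ such that $(\Psi_z,\Psi_y)=C(z)\det[f_j(y_k)]\big/\prod_{k<l}(y_k-y_l)$ for all $y$.
\end{Lemma}

\begin{proof}
By \eqref{eq:bethe}, each $f_j$ is a polynomial. So the ratio is a symmetric polynomial of degree less than $M$ in each $y_k$. By \eqref{eq:inversion} and a dimension count, the functions $y\mapsto\Psi_y(X)/W(X)$ are a basis of such polynomials. The coefficients of the ratio are
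\[
 a(X)=\oint\frac{\det[f_j(w_k)]}{\prod_{k<l}(w_k-qw_l)}\prod_kw_k^{-x_k}\frac{dw_k}{2\pi\ii},\qquad|w_k|=\tfrac12 .
\]

Split each column into its two terms. As vectors indexed by $j$, the first is proportional to $g_j(w)=1/((w-z_j)(z_j-qw))$, and the second to $g_j(w/q)$. Consider a choice of terms in which $k$ is the last column of the second kind. The pole at $w_k=0$ is cancelled by $w_k^M$. The poles at $w_k=qw_l$, $l>k$, are cancelled because columns $k$ and $l$ become proportional. There is no other pole inside the circle, so the $w_k$ integral vanishes.

Only the first terms remain. The integrand is now $O(w_1^{-2})$ at infinity, and its poles in $w_1$ outside the circle are the points $z_j$. The residue at $z_j$ is $(-1)^{j-1}z_j^{-x_1}\prod_{l\ne j}(z_l-qz_j)$ times an integrand of the same form with $z_j$ removed. By induction,
\[
 a(X)=(-1)^n\sum_\sigma\operatorname{sgn}\sigma\prod_{k<l}(z_{\sigma(l)}-qz_{\sigma(k)})\prod_kz_{\sigma(k)}^{-x_k}
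 =(-1)^n\frac{\prod_{k<l}(z_l-z_k)}{\prod_kz_k}\,\overline{\Psi_z(X)}.\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:var}
$\Var h_0=\dfrac{\kappa^2}{2\pi^2}\log M+O(1)$.
\end{Lemma}

\begin{proof}
Put $w=e^{\ii(\theta_k+\phi)}$, $d=\theta_k-\theta_j+\phi$ and $\Delta_k=Z(\theta_k+\phi)-Z(\theta_k)$. Write $Z'_k=Z'(\theta_k)$ and $\tilde K(d)=2q\sin d/(1-2q\cos d+q^2)$. By \eqref{eq:log}, the ratio of the second product in $f_j(w)$, including $w^M$, to the first is $e^{\ii(\Delta_k-\Theta(d))}$. Expanding this gives
\[
 f_j(w)=-\frac{Z'_k\,e^{\ii\Delta_k/2}\prod_l(z_l-qw)}{(1-q)z_jw}\,(P_{jk}+R_{jk}),
\]
where
\[
 P_{jk}=\frac1{Z'_k}\sin\frac{\Delta_k}2\cot\frac d2,\qquad
 R_{jk}=-\frac1{Z'_k}\Big(\sin\frac{\Delta_k}2\,\tilde K(d)+\cos\frac{\Delta_k}2\,K(d)\Big).
\]
The prefactors contribute $O(M^2)$ to \eqref{eq:varphi}, and the Vandermonde product contributes nothing. Let $A=P+R$, and let dots denote $\phi$ derivatives at $\phi=0$. Then
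\[
 M^2\Var h_0=\Tr(A^{-1}\dot A)^2-\Tr(A^{-1}\ddot A)+O(M^2).
\]

At $\phi=0$ we have $P=1$ and $A=G\operatorname{diag}(1/Z_k')$, so $\|A^{-1}\|\le C$. If $g$ is smooth and periodic, its Fourier series shows that the matrix $[g(\theta_k-\theta_j)]$ has trace norm $O(M)$. So the trace norms of $R$, $\dot R$ and $\ddot R$ are $O(1)$, $O(M)$ and $O(M^2)$. The trace norm of $A^{-1}-1=-A^{-1}R$ is $O(1)$.

For $j\ne k$ and $d=\theta_k-\theta_j$,
\begin{gather*}
 \dot P_{jk}=\tfrac12\cot\tfrac d2,\qquad \ddot P_{jk}=\tfrac{Z''(\theta_k)}{2Z'_k}\cot\tfrac d2-\tfrac12\csc^2\tfrac d2,\\
 \dot P_{kk}=O(1),\qquad\ddot P_{kk}=-\tfrac1{12}Z_k'^2+O(1).
\end{gather*}
The roots are $c/M$ apart and satisfy $|d|\le2\pi-c$. Hilbert's inequality \cite{MV} says that the matrix with off-diagonal entries $1/(\theta_k-\theta_j)$ and zero diagonal has norm at most $\pi$ divided by the least spacing. With Schur's test for the other terms, this gives $\|\dot P\|\le CM$ and $\|\ddot P\|\le CM^2$. Therefore
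\[
 M^2\Var h_0=\Tr\dot P^2-\Tr\ddot P+O(M^2)=\sum_k\frac{Z_k'^2}{12}-\sum_{j\ne k}\frac1{(\theta_k-\theta_j)^2}+O(M^2).
\]

The number $2\pi(k-j)/(\theta_k-\theta_j)$ is the average of $Z'$ between $\theta_j$ and $\theta_k$. Its square is $\frac12(Z_j'^2+Z_k'^2)+O((k-j)^2)$. Hence
\[
 M^2\Var h_0=\sum_{k=1}^n\frac{Z_k'^2}{4\pi^2}\Big(\frac{\pi^2}3-\sum_{j\ne k}\frac1{(k-j)^2}\Big)+O(M^2).
\]
Let $k^*=\min(k,n+1-k)$. The bracket equals $\frac1k+\frac1{n+1-k}+O(k^{*-2})$, and $Z'_k=M\kappa+O(k^*)$ by Lemma~\ref{lem:ground}. Summing over $k$ finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:thm}

\textit{Part (a).} Under $\cL$, the height $\lambda_x$ jumps at rate
\[
 R_x=\alpha^{-1}(1-q^{\eta_x})\Psi(\lambda+e_x)/\Psi(\lambda).
\]
The total rate $\sum_{x=1}^MR_x=E_0/\alpha$ is constant, so $v_M=E_0/(\alpha M)$ by translation invariance. By \eqref{eq:gf}, the mean vertical increment is $M^{-1}\sum_j\alpha b_r/(\alpha b_r+z_j)$. Now apply Lemma~\ref{lem:ground}. For later use, note that \eqref{eq:ids} gives $v_M=\kappa^2\gamma/\pi+O(M^{-1})$.

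\medskip
\textit{Two sum rules.} Let $\psi_m$ be the Bethe vectors divided by $\Psi$ and normalized in $L^2(\varpi)$. They are orthonormal, and $\cL\psi_m=-\omega_m\psi_m$. Write $h_0=\sum_m\hat h_m\psi_m$ and $p_m=|\hat h_m|^2$. By translation,
\[
 h_x=\sum_m\hat h_me^{-2\pi\ii\ell_mx/M}\psi_m .
\]
Since $\sum_{x=1}^Mh_x=0$, only states with $\ell_m\ne0$ occur, and all sums below are over those.

The Dynkin martingales $\mathcal N_m$ of the $\psi_m$ are uncorrelated, with variance $2\re\omega_m$ per unit time. For $\ell\ne0$, the function
\[
 \sum_{\ell_m=\ell}\hat h_m\psi_m=\frac1M\sum_{x=1}^Me^{2\pi\ii\ell x/M}h_x
\]
changes by an amount of modulus $1/M$ at each jump. Computing the variance of its martingale in two ways gives
\begin{equation}\label{eq:sum1}
 \sum_{\ell_m=\ell}p_m\re\omega_m=\frac{v_M}{2M}.
\end{equation}
Next, $\cL h_0=R_0-v_M$. If $\eta'$ denotes the gaps after a jump of $\lambda_0$, then
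\[
 \alpha^2\varpi(\eta)R_0^2=(1-q^{\eta_0})(1-q^{\eta'_1})\varpi(\eta').
\]
Therefore
\begin{equation}\label{eq:sum2}
 \sum_mp_m|\omega_m|^2\le\E R_0^2\le\alpha^{-2}.
\end{equation}

Fix a small $\epsilon$. Call $m$ \emph{low} if $|\omega_m|\le\epsilon$, and \emph{high} otherwise. Define
\[
 \beta_\ell=\frac{2\pi}M(\gamma|\ell|-\ii\tilde\gamma\ell),\qquad\tau_m=\frac{\re\omega_m}{\re\beta_{\ell_m}},\qquad
 \delta_m=\begin{cases}|\omega_m-\beta_{\ell_m}|/\re\beta_{\ell_m}&m\text{ low},\\1+\tau_m&m\text{ high}.\end{cases}
\]
In both cases $|1-\tau_m|\le\delta_m$. By \eqref{eq:sum1},
\begin{equation}\label{eq:mode}
 \sum_{\ell_m=\ell}p_m\tau_m=\frac{\kappa^2}{4\pi^2|\ell|}\big(1+O(M^{-1})\big).
\end{equation}
The next lemma says that, up to a bounded error over all scales together, mode $\ell$ relaxes at the single rate $\beta_\ell$.

\begin{Lemma}\label{lem:sat}
$\sum_mp_m\delta_m\le C$.
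\end{Lemma}

\begin{proof}
The sum of \eqref{eq:mode} over $\ell$ is $\frac{\kappa^2}{2\pi^2}\log M+O(1)$. By Lemma~\ref{lem:var}, so is $\sum_mp_m$. Hence
\begin{equation}\label{eq:deficit}
 \sum_mp_m(\tau_m-1)\le C .
\end{equation}
By \eqref{eq:sum2}, the high states have total weight $\sum p_m\le C$.

For a low state put $s_m=(N_m-|\ell_m|)/|\ell_m|\ge0$. We have $N^2\le2(N-|\ell|)^2+2\ell^2$ and $N\le C\epsilon M$. So for small $\epsilon$, \eqref{eq:omega} gives
\[
 \re\omega_m\ge\frac{\pi\gamma N_m}M,\qquad\tau_m-1\ge\frac{s_m}2-C\frac{|\ell_m|}M,\qquad\delta_m\le Cs_m+C\frac{|\ell_m|}M.
\]
The first inequality and \eqref{eq:sum1} give $\sum_{\rm low}p_m|\ell_m|/M\le C$. The second and \eqref{eq:deficit} then give $\sum_{\rm low}p_ms_m+\sum_{\rm high}p_m\tau_m\le C$. The third inequality completes the proof.
\end{proof}

\textit{Part (b).} Increments of $\bar\lambda$ are uncorrelated with each $h_x$, by translation invariance and $\sum_xh_x=0$. In time, $M\bar\lambda$ is a Poisson process of rate $Mv_M$. This accounts for the term $v_Mt/M$ in \eqref{eq:var1}. The rest is
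\[
 \Var(h_x(t)-h_0(0))=2\sum_mp_m\re\big(1-e^{-\omega_mt-2\pi\ii\ell_mx/M}\big).
\]
We have $|e^{-\omega_mt}-e^{-\beta_{\ell_m}t}|\le C\delta_m$. This is trivial for high states, and for low states it follows from $\re\omega_m\ge\frac12\re\beta_{\ell_m}$. By Lemma~\ref{lem:sat} we may thus replace $\omega_m$ by $\beta_{\ell_m}$ and $p_m$ by $p_m\tau_m$, at a cost $O(1)$. Then \eqref{eq:mode} gives
\[
 \Var(h_x(t)-h_0(0))=\frac{\kappa^2}{\pi^2}\sum_{1\le\ell\le M/2}\frac{1-\re e^{-2\pi\ell\zeta/M}}\ell+O(1),\qquad\zeta=\gamma t+\ii(x-\tilde\gamma t).
\]
Reduce $\zeta$ modulo $\ii M$ so that $|\im\zeta|\le M/2$. Then $|\zeta|$ is comparable to $|x|+t$. Put $L=\min(M,1+|\zeta|)$. The terms with $\ell\le M/L$ contribute $O(1)$. For $\ell>M/L$ the exponentials contribute $O(1)$, by summation by parts. So the sum is $\log L+O(1)$, which proves \eqref{eq:var1}.

For \eqref{eq:var2}, formula \eqref{eq:gf} gives $\Var(\bar\lambda^{r+d}-\bar\lambda^r)=O(d/M)$. The rest of the variance is $2\sum_mp_m\re(1-\Pi_m)$, where $\Pi_m$ is the eigenvalue of $\Lambda_{r+d}\cdots\Lambda_{r+1}$ on $\psi_m$. Always $|\Pi_m|\le1$. For low states, apply \eqref{eq:linear} to $f=\log(1+ae^{-\ii\theta})$, where $a=\alpha b_{r'}$ for each of the $d$ rows $r'$. Here $\re f'=-a\sin\theta/|a+e^{\ii\theta}|^2$. So \eqref{eq:pos} gives, for small $\epsilon$,
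\[
 |\Pi_m|\le e^{-cdN_m/M},\qquad|1-\Pi_m|\le CdN_m/M .
\]
By \eqref{eq:sum1}, the sum of $p_mN_m$ over the low states of each momentum is at most $C$. Using the second bound for $|\ell_m|\le M/d$ and the first for $|\ell_m|>M/d$, we get
\[
 \sum_mp_m\big|\Pi_m-\mathbf 1_{|\ell_m|\le M/d}\big|\le C .
\]
Finally, $2\sum_{|\ell_m|>M/d}p_m=\pi^{-2}\kappa^2\log d+O(1)$ by \eqref{eq:mode} and Lemma~\ref{lem:sat}.

\medskip
\textit{Part (c).} By stationarity, $\psi_m(0)=\int_{-\infty}^0e^{\omega_ms}d\mathcal N_m(s)$. Put
\[
 Y=\sum_m\hat h_m\int_{-\infty}^0e^{\beta_{\ell_m}s}\,d\mathcal N_m(s).
\]
For $\omega=\omega_m$ and $\beta=\beta_{\ell_m}$,
\[
 2\re\omega\int_0^\infty|e^{-\omega s}-e^{-\beta s}|^2ds=\frac{\re(\omega+\beta)}{\re\beta}\,\frac{|\omega-\beta|^2}{|\omega+\bar\beta|^2}\le\delta_m .
\]
So Lemma~\ref{lem:sat} gives $\E|h_0(0)-Y|^2\le C$. In terms of the martingales $d\mathcal M_y=d\lambda_y-R_y\,ds$,
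\[
 \re Y=\sum_{y=1}^M\int_{-\infty}^0\varphi_{-s}(y)\,d\mathcal M_y(s),\qquad
 \varphi_s(y)=\frac1M\re\sum_{\ell\ne0}e^{-\beta_\ell s+2\pi\ii\ell y/M}.
\]
Set $\varphi_s=0$ for $s<0$, and $\Gamma_y(s)=\varphi_{t-s}(y-x)-\varphi_{-s}(y)$. Since $t\le M$, the numerator in (c) differs by $O(1)$ in $L^2$ from
\[
 U=\sum_y\int_{-\infty}^t\Gamma_y(s)\,d\mathcal M_y(s).
\]
By \eqref{eq:var1}, $\E U^2\sim\pi^{-2}\kappa^2\log(|x|+t)$. The jumps of this martingale are at most $2$. Its total quadratic variation $[U]$ satisfies
\[
 [U]-\E U^2=\sum_y\int_{-\infty}^t\Gamma_y(s)^2\,d\tilde\lambda_y(s),\qquad\tilde\lambda_y(s)=\lambda_y(s)-v_Ms .
\]

By Parseval's identity, $\sum_y\varphi_s(y)^2\le C(1+s)^{-1}$ and $\sum_y(\partial_s\varphi_s(y))^2\le C(1+s)^{-3}$. Treat the intervals $(-\infty,0]$ and $(0,t]$ separately, and let $s^*$ be the right endpoint. On each interval,
\[
 \sum_y\Gamma_y(s)^2\le\frac{C}{1+s^*-s},\qquad \sum_y|\partial_s\Gamma_y(s)^2|\le\frac C{(1+s^*-s)^2}.
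\]
Also $\|\tilde\lambda_y(s)-\tilde\lambda_y(s^*)\|_2\le C(1+s^*-s)^{1/2}$ by \eqref{eq:var1}. Integrating by parts, we obtain $\|[U]-\E U^2\|_2\le C$.

Thus, after division by $(\E U^2)^{1/2}$, the jumps tend to $0$ uniformly and the quadratic variation tends to $1$ in probability. The martingale central limit theorem \cite[Chapter VIII]{JS} gives (c). \qed

\section{Proof of Corollary~\ref{cor:hessian}}\label{sec:cor}

Let $f$ and $g$ have the same parity, and let $c_1=f^{\dr}(B)/g^{\dr}(B)$. The function $(f-c_1g)^{\dr}$ vanishes at $\pm B$. So the first identity in \eqref{eq:diff} gives
\begin{equation}\label{eq:ratio}
 \frac{d}{dB}\,\frac{f^{\dr}(B)}{g^{\dr}(B)}=\frac{\partial_\theta(f-c_1g)^{\dr}(B)}{g^{\dr}(B)}.
\end{equation}
For even $f$, \eqref{eq:ids} gives $\partial_\rho\langle f\rangle=f^{\dr}(B)/\kappa$. Applying \eqref{eq:ratio} with $g=1$, and then the second identities in \eqref{eq:diff} and \eqref{eq:ids}, we get
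\[
 \partial_\rho^2\langle f\rangle=\frac{\pi}{\kappa^3}(f')^{\dr}(B)=\frac{\pi^2}{\kappa^4}\langle f''\rangle .
\]
Put $\sigma=\log\alpha$. Both $u$ and $v$ in \eqref{eq:uv} have the form $\langle\re F(\sigma+\ii\theta)\rangle$, with $F$ holomorphic in the strip $|\theta|<\pi$ and real on the real axis. So both solve
\begin{equation}\label{eq:pde}
 \big(\partial_\rho^2+\pi^2\kappa^{-4}\partial_\sigma^2\big)(\cdot)=0 .
\end{equation}
The Cauchy--Riemann equations and \eqref{eq:ids} give
\[
 u_\sigma=\frac\kappa\pi(\chi\sin)^{\dr}(B),\qquad v_\sigma=-\frac{(1-q)\kappa}{\pi\alpha}\sin^{\dr}(B),\qquad
 \chi(\theta)=\int\frac{\alpha b\,\nu(db)}{1+2\alpha b\cos\theta+\alpha^2b^2}.
\]
By \eqref{eq:pos}, $u_\sigma>0$. Since $u\to0$ as $\alpha\to0$ and $u\to\rho$ as $\alpha\to\infty$, the function $V$ is well defined and smooth.

Substituting $v=V(\rho,u)$ in \eqref{eq:pde} gives
\[
 \big(V_{\rho\rho}+2u_\rho V_{\rho u}+u_\rho^2V_{uu}\big)+\pi^2\kappa^{-4}u_\sigma^2V_{uu}=0 .
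\]
So the values of the quadratic form $D^2V$ on two independent vectors add up to zero. Hence either $\det D^2V<0$ or $D^2V=0$. To exclude the latter, we show that $V_u=v_\sigma/u_\sigma$ has a nonzero $B$ derivative at fixed $\alpha$.

By \eqref{eq:ratio}, it suffices to prove that $\Phi'(B)>0$, where $\Phi=((\chi-c_1)\sin)^{\dr}/\sin$ and $c_1$ is chosen so that $\Phi(B)=0$. Because $\Phi(B)=0$, the integral equation on $[0,B]$ can be written as
\[
 \Phi=\chi-c_1+\mathcal P\big[\Phi(\min(\cdot,B))\big],
\]
where
\[
 \mathcal Pg(\theta)=\frac1{2\pi}\int_0^\pi\big(K(\theta-\theta')-K(\theta+\theta')\big)\frac{\sin\theta'}{\sin\theta}\,g(\theta')\,d\theta'.
\]
The operator $\mathcal P$ multiplies $\sin m\theta/\sin\theta$ by $q^m$. The semigroup $S_t$ of the diffusion $\partial_\theta^2+2\cot\theta\,\partial_\theta$ on $(0,\pi)$ multiplies it by $e^{-t(m^2-1)}$. We have $q^m=\int e^{-tm^2}\varsigma(dt)$ for a $\frac12$-stable law $\varsigma$, and therefore $\mathcal P=\int e^{-t}S_t\,\varsigma(dt)$.

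A one-dimensional diffusion maps nondecreasing functions to nondecreasing functions, by coupling. Hence so does $\mathcal P$, and its norm is $q<1$. Since $\chi$ is increasing, every term in the Neumann series for $\Phi$ is nondecreasing on $[0,B]$. Thus $\Phi'(B)\ge\chi'(B)>0$, and the corollary is proved. \qed

\end{document}
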